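# A generalization of Brakke's regularity theorem for unequal surface tensions and mobilities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a weak multiphase mean curvature flow in $\mathbb R^n$ which is close at one scale to a flat interface, or to a calibrated simplex junction of any order, is a $C^{1,\alpha}$ image of that cone. Each pair of phases may have its own surface tension and mobility. Consequently, under the strict triangle inequalities, every BV solution satisfying Brakke's inequality is smooth almost everywhere. For equal tensions and mobilities, the flat case goes back to Brakke in 1978, and the triple junction was treated by Stuvard and Tonegawa in 2025.

## 1 Introduction

In 1978, Brakke [B] showed that a weak mean curvature flow of unit density is smooth wherever it is close to a plane, and hence smooth almost everywhere. His model was the motion of grain boundaries, all carrying the same energy per unit area. Modern proofs, which allow a forcing term, are in [KT] and [DGS].

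Two lines of later work concern us. The first replaces the plane by a junction. In the static case, triple junctions and tetrahedral points were treated by Taylor [T], Simon [Si], and Colombo, Edelen and Spolaor [CES]. White [W] announced results on the singular sets of minimizing fluid interfaces. For flows, triple junctions were treated by Tonegawa and Wickramasekera [TW], Schulze and White [SW], and Stuvard and Tonegawa [ST2]. These three results concern equal tensions and rely on Huisken's monotonicity formula.

The second line lets the tension depend on the pair of phases, as it does in real materials. Assuming convergence of the energies, Laux and Otto [LO1, LO2] showed that the thresholding scheme produces BV solutions which satisfy Brakke's inequality. Weak–strong uniqueness was proved for planar networks by Fischer, Hensel, Laux and Simon [FHLS], and for double bubbles by Hensel and Laux [HL].

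To our knowledge, no counterpart of Brakke's theorem was known in this second setting, even near a flat interface. There are two obstacles. Small pieces of other phases may lie along an interface, and their boundaries may have lower tension, so the density bound needed in Brakke's theorem is not available. For minimizers such pieces are removed by comparison [Le], but a flow has no competitors. Also, Huisken's formula is lost when different interfaces move at different multiples of their curvature. In this paper we overcome both obstacles, near flat interfaces and near junctions.

We fix some notation; the full definitions are in Section 2. There are phases $E_0(t),\dots,E_N(t)$ in $\mathbb R^n$, and $m=n-1\ge1$. The interface between $E_a$ and $E_b$ has tension $\sigma_{ab}>0$. It moves by $\beta_{ab}>0$ times its mean curvature, up to a forcing of size $\Lambda$. A *flow* is a BV solution of this problem satisfying Brakke's inequality. Its energy measure $\mu=\mu_t\,dt$ may have a hidden part $\mu'$.

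A *calibration of order* $k$ consists of points $p_0,\dots,p_N\in\mathbb R^n$, with $p_0,\dots,p_k$ affinely independent, such that $|p_a-p_b|=\sigma_{ab}$ for $a<b\le k$ and $|p_a-p_b|<\sigma_{ab}$ for the other pairs $a<b$. Its cone has cells
$$K_i=\{x:\langle p_i-p_j,x\rangle\ge0\text{ for all }j\le k\}\quad(i\le k),\qquad K_a=\emptyset\quad(a>k).$$
Let $\mu^0$ be the energy measure of this cone, viewed as a static flow, and let $Q_r=B_r\times(-r^2,r^2)$.

**Theorem 1.1.** *Fix a calibration of order $k$, $0\le k\le n$. There is $\alpha\in(0,1)$, and for each $\tau>0$ there is $\varepsilon>0$, with the following property. Suppose that a flow in $Q_4$ satisfies*
$$\Lambda\le\varepsilon,\qquad \int_{-16}^{16}\sum_a|(E_a(t)\triangle K_a)\cap B_4|\,dt\le\varepsilon,\qquad \mu(Q_4)\le\mu^0(Q_4)+\varepsilon. \tag{1.2}$$
*Then $\mu'=0$ in $Q_1$, and there is $F:\mathbb R^n\times\mathbb R\to\mathbb R^n$ with $\|F-x\|_{C^{1,\alpha}}\le\tau$ such that, up to null sets,*
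$$E_a(t)\cap B_1=\{x\in B_1:F(x,t)\in K_a\}\qquad\text{for all }a\text{ and }|t|<1. \tag{1.3}$$
*At each point of $Q_1$, the interfaces through that point meet at the same angles as in the cone. If $\Lambda=0$, they are smooth away from the junctions.*

The cases $k=0,1,2,3$ are a single phase, a flat interface, a triple junction and a quadruple junction. Call a point *regular* if (1.3) holds near it, after relabeling, rotating and rescaling, with $k=0$ or $k=1$.

**Theorem 1.4.** *Suppose that $\sigma_{ab}<\sigma_{ac}+\sigma_{cb}$ for all distinct $a,b,c$, and let the $\beta_{ab}>0$ be arbitrary. For every flow with $\mu'=0$, the non-regular points form a closed set whose slice at almost every time is $\mathcal H^m$-null.*

Theorem 1.4 applies to the limits obtained in [LO1, LO2]. Both theorems apply to equilibria with bounded mean curvature, minimizing or not. Strictness cannot be dropped from Theorem 1.1: if $\sigma_{01}=\sigma_{02}+\sigma_{21}$, a thin flat layer of phase 2 between phases 0 and 1 satisfies (1.2) and violates (1.3). We do not address existence of flows, junctions without a calibration, or the best value of $\alpha$.

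The last step of the proof draws on the theorem of Liang and Zhang [LZ], which generalizes [DDT]. They show that closeness to simplicial cones at every point and scale yields a parameterization. They build it by induction on the spines, using the quantitative separation of branches. We do not quote their theorem, which is static and gives a bi-Hölder map. First we work only at the points where the closeness holds, obtaining a Lipschitz approximation of the whole partition. This lets us prove that the closeness improves at smaller scales, and therefore holds everywhere. Then their induction on spines, applied to first-order jets, produces $F$.

Closeness is measured by the defect in the paired calibration of Lawlor and Morgan [LM]. Its evolution inequality is a local form of the relative energy inequality of [FHLS] (see also [MR]), and it replaces Huisken's formula. Foreign phases are controlled by the argument of Allard's strong constancy lemma [A2]. The decay argument follows De Giorgi's scheme.

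Section 2 introduces flows, cones and the excess. Section 3 treats a single time slice, and Section 4 the linearized flow. Section 5 proves the decay of the excess. Section 6 constructs $F$ and proves Theorem 1.4.

## 2 Notations and geometric facts

### 2.1 Basic notations

We write $X=(x,t)$ and $Q_r(X)=X+Q_r$. For $Y=(y,s)$, let $d(X,Y)=\max(|x-y|,|t-s|^{1/2})$. For partitions $\mathcal E,\mathcal E'$, the volume of the part of $U$ where they differ is $|\mathcal E-\mathcal E'|_U$. We use the basic theory of partitions of finite perimeter [M] freely.

A *jet* on a closed set $S\subset\mathbb R^n\times\mathbb R$ is a map $\omega=(\omega^0,\omega^1):S\to\mathbb R\times\mathbb R^n$. Its norm is the least $M$ such that $|\omega|\le M$ and, for all $X,Y\in S$,
$$|\omega^1(X)-\omega^1(Y)|\le Md(X,Y)^\alpha,\qquad |\omega^0(Y)-\omega^0(X)-\langle\omega^1(X),y-x\rangle|\le Md(X,Y)^{1+\alpha}.$$
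The $C^{1,\alpha}$ norm of a function $f$ is the norm of $(f,\nabla f)$. Whitney's theorem extends every jet to a function of comparable norm. The proof in [St, Chapter VI] applies with parabolic cubes.

A constant is *geometric* if it depends only on $n$, the $\sigma_{ab}$, $\beta_{ab}$, $p_a$, and the number $\theta_0$ below. The letters $c,C$ denote such constants.

### 2.2 Definitions and properties of flows and cones

Fix $\theta_0>0$. Let $\Gamma_{ab}=\partial^*E_a\cap\partial^*E_b$, with unit normal $\nu_{ab}$ pointing into $E_a$.

**Definition 2.1** (flow). A flow consists of partitions $\mathcal E(t)=(E_a(t))$, continuous in $L^1_{\rm loc}$, a Radon measure $\mu=\mu_t\,dt$, and vector fields $V,h\in L^2_{\rm loc}(\mu)$ and $g$, with $|g|\le\Lambda$, subject to the following.

- **(F1)** For a.e. $t$, the partition has locally finite perimeter and $\mu_t=\sum_{a<b}\sigma_{ab}\mathcal H^m\llcorner\Gamma_{ab}+\mu_t'$. Here $\mu'_t$ is zero or $m$-rectifiable with density at least $\theta_0$. The fields $V,h,g$ are normal to the tangent plane $S$ of $\mu_t$.
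- **(F2)** For a.e. $t$, $\int\operatorname{div}_SY\,d\mu_t=-\int h\cdot Y\,d\mu_t$ for all $Y\in C^1_c$.
- **(F3)** $\partial_t\mathbf 1_{E_a}+V\cdot D\mathbf 1_{E_a}=0$ and $V=\beta(h+g)$. The function $\beta$ lies between $\min\beta_{ab}$ and $\max\beta_{ab}$, and equals $\beta_{ab}$ at points of $\Gamma_{ab}$ where $\mu_t$ has density $\sigma_{ab}$.
- **(F4)** $\mathcal D(\varphi):=\int(\partial_t\varphi+\nabla\varphi\cdot V-\varphi\,h\cdot V)\,d\mu\ge0$ for all $0\le\varphi\in C^1_c$.

The flows of [ST1], which have equal tensions, are examples where $\mu'$ may be present. By (F4), $\mathcal D$ is a Radon measure. Outside a null set of times, (F1) and (F2) hold, $h\in L^2_{\rm loc}(\mu_t)$, and
$$\mu_t(\varphi)\Big|_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int(\partial_t\varphi+\nabla\varphi\cdot V-\varphi\,h\cdot V)\,d\mu_t\,dt-\mathcal D(\varphi\mathbf 1_{(t_1,t_2)}). \tag{2.2}$$
We discard this null set from now on.

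**Definition 2.3** (cones and models). Let $I=\{0,\dots,k\}$ and $\xi_{ij}=(p_i-p_j)/\sigma_{ij}$ for $i,j\in I$. For $\emptyset\ne J\subset I$, the *cone* $\mathcal K^J$ has cells $K_i=\{x:\langle p_i-p_j,x\rangle\ge0\ \forall j\in J\}$, $i\in J$. The partition with a single phase $a\notin I$ is also a cone, with $J=\{a\}$. A *model* is a translate of a cone.

The *faces* of a cone are the sets $\Sigma_L=\bigcap_{i\in L}K_i$ with $|L|\ge2$. The faces $\Sigma_{ij}$ are its *sheets*, and $\Sigma$ is their union. A *spine* is the union of the faces of a given dimension.

**Remark 2.4.** Order 0 is calibrated by $p_a=0$. Under the strict triangle inequalities, order 1 is calibrated by $p_a=\frac12(\sigma_{a1}-\sigma_{a0})\nu$, where $\nu$ is any unit vector and $\sigma_{aa}=0$. If the $\sigma_{ab}$ are the edge lengths of a nondegenerate Euclidean simplex, then every order $k\le\min(n,N)$ is calibrated, by projecting the vertices onto the span of a face.

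For $j\in I$, let $q_j$ be the vector in the span of the $\xi_{il}$ with $\langle p_j-p_l,q_j\rangle=1$ for all $l\in I\setminus\{j\}$. The next lemma is the separation of branches of [LZ] for our cones.

**Lemma 2.5.** *If $y\in\Sigma_L$ and $y'\in\Sigma_{L'}$, then $\operatorname{dist}(y,\Sigma_{L\cup L'})\le C|y-y'|$.*

*Proof.* Fix $i\in L$. For $j\in L'$, the number $s_j=\langle p_i-p_j,y\rangle$ lies in $[0,C|y-y'|]$. The point $y+\sum_{j\in L'}s_jq_j$ belongs to $\Sigma_{L\cup L'}$. ∎

### 2.3 Geometric facts about the excess

Let $u=\sum_ap_a\mathbf 1_{E_a}$. For a rotation $R$, the *excess measure* is $\eta^R_t=\mu_t-\operatorname{div}(Ru)$. We write $\eta^R=\eta^R_t\,dt$ and omit $R$ when $R=\mathrm{Id}$. Define the *foreign part* $\mu_t^f=\mu_t-\sum_{i<j\le k}\sigma_{ij}\mathcal H^m\llcorner\Gamma_{ij}$. Then
$$\eta^R_t=\tfrac12\sum_{i<j\le k}\sigma_{ij}|\nu_{ij}-R\xi_{ij}|^2\,\mathcal H^m\llcorner\Gamma_{ij}+\eta_t^f,\qquad c\mu^f_t\le\eta^f_t\le2\mu^f_t. \tag{2.6}$$
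From this, and from testing $\mu_t=\eta_t^R+\operatorname{div}(Ru)$ with a cutoff, we get for $r'<r$
$$\eta^{R'}_t\le C\eta_t^R+C|R-R'|^2\mu_t,\qquad \mu_t(B_{r'}(x))\le\eta^R_t(B_r(x))+\frac{Cr^n}{r-r'}. \tag{2.7}$$
Finally, set $\mathbf E(X,r,R)=r^{-m-2}\eta^R(Q_r(X))+\Lambda r$.

**Lemma 2.8.** *Let $r'<r$ and $\mathbf E=\mathbf E(X,r,R)\le1$. For all times $s,s'$ of $Q_{r'}(X)$,*
$$\eta^R_s(B_{r'}(x))+\int_{Q_{r'}(X)}(|V|^2+|h|^2)\,d\mu\le Cr^m\mathbf E,\qquad|\mathcal E(s)-\mathcal E(s')|_{B_{r'}(x)}\le Cr^n\mathbf E^{1/2},$$
*where $C$ also depends on $r'/r$.*

*Proof.* We may take $X=0$, $r=1$, $R=\mathrm{Id}$. Let $\varphi=\chi^2$, where $\chi\in C_c^\infty(Q_1)$ equals 1 on $Q_{r'}$. By (F3),
$$\frac d{dt}\int\varphi\operatorname{div}u=\int\partial_t\varphi\operatorname{div}u+\sum_{a<b}\int_{\Gamma_{ab}}\langle\nabla\varphi,p_a-p_b\rangle\langle V,\nu_{ab}\rangle.$$
Subtract this from (2.2). On $\Gamma_{ij}$ with $i,j\in I$, the terms containing $\nabla\varphi$ combine to $\sigma_{ij}\langle V,\nu_{ij}\rangle\langle\nabla\varphi,\nu_{ij}-\xi_{ij}\rangle$. The other such terms are bounded by $C|\nabla\varphi||V|\mu^f_t$. Since $h\cdot V\ge c|V|^2-C\Lambda^2$, Young's inequality and (2.6) give
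$$\eta_s(\varphi)+c\int_{\{t<s\}}\varphi|V|^2d\mu\le C\int(|\nabla\chi|^2+|\partial_t\varphi|)\,d\eta+C\Lambda^2\mu(\varphi).$$
By (2.7), $\mu(\operatorname{spt}\varphi)\le C$, and the first estimate follows. By (F3), $|\mathcal E(s)-\mathcal E(s')|_{B_{r'}}\le C\int_{Q_{r'}}|V|\,d\mu$, which gives the second. ∎

**Lemma 2.9.** *A sequence of time slices with $\eta_t(B_1)\to0$ has a subsequence converging in $L^1(B_1)$ to a model. Hence, for each $\varepsilon>0$ there is $\delta>0$ such that $\eta_t(B_r(x))\le\delta r^m$ implies $|\mathcal E(t)-\mathcal K|_{B_r(x)}\le\varepsilon r^n$ for some model $\mathcal K$.*

*Proof.* By (2.7) the perimeters are locally bounded, so a subsequence converges. By (2.6), the perimeter of each phase $a\notin I$ tends to zero. So in the limit either one such phase fills $B_1$, or all are absent.

In the second case, the inequality $|Du|-\operatorname{div}u\le\eta_t$ and lower semicontinuity give $|Du|=\operatorname{div}u$ for the limit. Thus $\nu_{ij}=\xi_{ij}$, and $Du$ is symmetric and nonnegative. Hence $u$ is the gradient of a convex function. This function is $\max_{i\in J}(\langle p_i,x\rangle+c_i)$, where $J$ lists the phases present. By affine independence, the limit is a translate of $\mathcal K^J$. ∎

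## 3 Lipschitz approximation of a time slice

In this section the time is fixed and omitted from the notation.

### 3.1 Approximation of the partition

**Lemma 3.1.** *There are $\delta_0,c_0>0$ with the following property. Suppose that $\eta(B_r(x))\le\delta_0r^m$ for all $r\le r_0$, and that $E_a$ has density $1$ or $\frac12$ at $x$. Then $|E_a\cap B_r(x)|\ge c_0r^n$ for all $r\le r_0$.*

*Proof.* A nonempty cell of a model is a translate of one of finitely many convex cones with interior. So there is $c_0<|B_1|/4$ such that a cell meeting $B_{r/2}(x)$ has volume at least $2c_0r^n$ in $B_r(x)$. Take $\delta_0$ from Lemma 2.9 with $\varepsilon=2^{-n-1}c_0$.

If $|E_a\cap B_r(x)|<c_0r^n$, then cell $a$ of the approximating model misses $B_{r/2}(x)$. Hence $|E_a\cap B_{r/2}(x)|<c_0(r/2)^n$. Iterating contradicts the density assumption. ∎

In particular, if $|\mathcal E-\mathcal K|_{B_r(x)}\le\varepsilon r^n$ with $\varepsilon<c_0$ and $r\le r_0$, then such a point satisfies
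$$\operatorname{dist}(x,\text{cell }a\text{ of }\mathcal K)\le(\varepsilon/c_0)^{1/n}r. \tag{3.2}$$

The next lemma turns closeness at all scales into a map. Its proof uses the classical shortest-path solution of a system of difference inequalities.

**Lemma 3.3.** *Let $K_i$, $i\in J\subset I$, be the cells of $\mathcal K^J$. Let $(\mathcal X,d)$ be a metric space with a map $x:\mathcal X\to\mathbb R^n$ and subsets $Z_i$, $i\in J$. Assume:*

1. *$\operatorname{dist}(x(Y),K_i)\le s$ for all $Y\in Z_i$;*
2. *whenever at most $k+1$ points $Y_l\in Z_{i_l}$ have mutual distances less than $r$, there is $z\in\mathbb R^n$ with $\operatorname{dist}(x(Y_l)-z,K_{i_l})\le\lambda r$ for all $l$.*

*Then there is $P:\mathcal X\to\mathbb R^n$ with $|P|\le Cs$ and $\operatorname{Lip}P\le C\lambda$, such that $x(Y)-P(Y)\in K_i$ for all $Y\in Z_i$.*

*Proof.* Let $M=\max\sigma_{ij}$, and for $i\ne j$ define
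$$D_{ij}(Y)=\min\Big\{kMs,\ \inf_{Y'\in Z_i}\big[\langle p_i-p_j,x(Y')\rangle+(k+1)M\lambda\,d(Y,Y')\big]\Big\}.$$
This function is $C\lambda$-Lipschitz, and it is at least $-Ms$ by (1).

We claim that $\sum_lD_{i_li_{l+1}}(Y)\ge0$ for each cycle of distinct indices. This is clear if one term equals $kMs$. Otherwise, take any points $Y_l\in Z_{i_l}$, and let $r$ be the diameter of this set of points. The vectors $p_{i_l}-p_{i_{l+1}}$ sum to zero, so (2) gives
$$\sum_l\langle p_{i_l}-p_{i_{l+1}},x(Y_l)\rangle\ge-(k+1)M\lambda r.$$
Since $\sum_ld(Y,Y_l)\ge r$, the claim follows.

Fix $i_0\in J$. Let $c_j(Y)$ be the least sum of the weights $D(Y)$ along a path from $i_0$ to $j$. By the claim, only simple paths matter, and $c_j\le c_i+D_{ij}$. For $Y\in Z_i$ this gives $c_j-c_i\le\langle p_i-p_j,x(Y)\rangle$. So $P=-\sum_{j\in J}c_jq_j$ has the required properties. ∎

Fix $\lambda_0\le1/100$ with $\lambda_0\sigma_{ij}|q_j|\le\frac12$ for all $i,j\in I$.

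**Proposition 3.4.** *There is a geometric $\varepsilon_1>0$ with the following property. Let $\mathcal K$ be a cone with $|\mathcal E-\mathcal K|_{B_{10}}\le\varepsilon\le\varepsilon_1$, and let $\eta(B_{10})\le e\le\varepsilon_1$. Then there is $W:\mathbb R^n\to\mathbb R^n$ with $|W|\le C\varepsilon^{1/n}$ and $\operatorname{Lip}W\le\lambda_0$, such that $\Phi=\mathrm{id}+W$ satisfies:*

*(a) $|\mathcal E-\Phi(\mathcal K)|_{B_9}\le Ce^{n/m}$.*

*(b) There are sets $G_{ij}\subset\Gamma_{ij}\cap\Phi(\Sigma_{ij})$ on which $\mu=\sigma_{ij}\mathcal H^m$ and $\nu_{ij}$ equals the normal $\hat\nu_{ij}$ of $\Phi(\Sigma_{ij})$. With $G=\bigcup G_{ij}$,*
$$\mu(B_8\setminus G)+\mathcal H^m(B_8\cap\Phi(\Sigma)\setminus G)\le Ce.$$

*(c) The functions $\hat w_{ij}=\langle W,\xi_{ij}\rangle$ satisfy*
$$\int_{\Sigma_{ij}\cap B_7}|\nabla\hat w_{ij}|^2\le C\int_{\Phi(\Sigma_{ij})\cap B_8}|\hat\nu_{ij}-\xi_{ij}|^2\le Ce.$$

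*Proof.* Choose small geometric constants in the order $\lambda$, $\delta$, $\varepsilon_1$. Call $x\in B_9$ *good* if $\eta(B_r(x))\le\delta r^m$ for all $r\le1$.

At each bad point, choose a radius violating this inequality and exceeding half the supremum of such radii. By Vitali's lemma, the bad set is covered by balls $B_{5r_l}(x_l)$ with $\sum r_l^m\le e/\delta$ and $\eta(B_{10r_l}(x_l))\le Cr_l^m$. By (2.7), the bad set has $\mu$-measure at most $Ce$. Its volume is at most $Ce^{n/m}$.

Let $Z_a$ be the set of good points where $E_a$ has density $1$ or $\frac12$. By Lemma 3.1, $Z_a$ is empty if $\mathcal K$ has no cell $a$. If $\mathcal K$ has only one cell, take $W=0$. Otherwise we apply Lemma 3.3 with $\mathcal X=\mathbb R^n$.

Condition (1) holds with $s=C\varepsilon^{1/n}$ by (3.2). For $r\ge\frac14$, condition (2) holds with $z=0$. For $r<\frac14$, apply Lemma 2.9 in $B_{2r}(Y_1)$ and (3.2) at each $Y_l$. This gives (2), because in a bounded region each model with phases in $I$ is a translate of $\mathcal K^I$, whose cell $i\in J$ lies in that of $\mathcal K^J$. Put $\Phi=(\mathrm{id}-P)^{-1}$. Then $Z_i\subset\Phi(K_i)$, which proves (a).

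Since $\delta$ is small, (2.6) shows that $\mu^f$-almost every point is bad. It also shows that $|\nu_{ij}-\xi_{ij}|^2\le C\delta$ at almost every good point of $\Gamma_{ij}$. The good points of $\Gamma_{ij}$ lie in $\Phi(\Sigma_{ij})$, so $\nu_{ij}=\hat\nu_{ij}$ at almost all of them. Up to a null set, they form $G_{ij}$.

Let $\hat u$ be the function $u$ of the partition $\Phi(\mathcal K)$. Then $\operatorname{div}\hat u\ge c\mathcal H^m\llcorner\Phi(\Sigma)$, and $\operatorname{div}\hat u=\operatorname{div}u$ on $G$. For a cutoff $\varphi$ between $B_8$ and $B_9$,
$$\int_{G^c}\varphi\operatorname{div}\hat u=\int_{G^c}\varphi\operatorname{div}u-\int\nabla\varphi\cdot(\hat u-u)\le Ce.$$
This proves (b), and with (2.6) the second inequality in (c). For the first, if $v$ is tangent to $\Sigma_{ij}$, then $\partial_v\hat w_{ij}=\langle\xi_{ij}-\hat\nu_{ij},\partial_v\Phi\rangle$. ∎

### 3.2 Control of the foreign phases

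**Lemma 3.5.** *Let $\vartheta$ be a Radon measure on the disc $D_2\subset\mathbb R^m$. Suppose that $\nabla\vartheta=\operatorname{div}A+f$, where $A$ and $f$ are measures of mass at most $H$. Fix $\varphi\in C_c^\infty(D_2)$ with $\int\varphi=1$. Then the absolutely continuous part of $\vartheta$ satisfies*
$$|\{y\in D_1:|\vartheta^{ac}(y)-\vartheta(\varphi)|>s\}|\le C_\varphi H/s.$$

*Proof.* We follow [A2]. Mollifications of $\vartheta$ converge a.e. to $\vartheta^{ac}$, so we may assume that all data are smooth. Let $\chi$ be a cutoff equal to 1 on a disc $D'$ which compactly contains $D_1\cup\operatorname{spt}\varphi$. Put
$$v=\Delta^{-1}\big(\operatorname{div}\operatorname{div}(\chi A)+\operatorname{div}(\chi f)\big).$$
The Calderón–Zygmund weak $(1,1)$ estimate gives $|D_2\cap\{|v|>s\}|\le CH/s$. By duality, $|\int v\psi|\le CH\|\psi\|_{C^1}$ for $\psi\in C_c^\infty(D_2)$.

The function $\vartheta-v$ is harmonic in $D'$, and its gradient is $O(H)$ when tested against $C^2$ functions. By the mean value property, this gradient is $O(H)$ pointwise on a smaller disc. Hence $\vartheta-v=\vartheta(\varphi)+O(H)$ on $D_1$. ∎

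**Proposition 3.6.** *After decreasing $\varepsilon_1$, the following holds. If $i,j\in I$, $|\mathcal E-\mathcal K^{\{i,j\}}|_{B_{10}}\le\varepsilon_1$ and $\eta(B_{10})\le\varepsilon_1$, then*
$$\eta(B_1)\le CH,\qquad\text{where }H=\int_{B_4}\big(\langle x,\xi_{ij}\rangle^2+|h|^2\big)\,d\mu.$$

*Proof.* Let $\xi_{ij}=e_n$ and $x=(x',x_n)$. Let $\nu=(\nu',\nu_n)$ be a unit normal of $\mu$. Testing (F2) with $\chi^2x_ne_n$, for a cutoff $\chi$, gives Allard's tilt estimate $\int_{B_3}|\nu'|^2d\mu\le CH$.

Let $\zeta(x_n)$ be a cutoff between $[-1,1]$ and $(-2,2)$, and let $\vartheta$ be the projection of $\zeta\mu$ to $D_2$. For a horizontal field $Y(x')$,
$$\operatorname{div}_S(\zeta Y)=\zeta\operatorname{div}Y-\zeta\langle\nu',DY\nu'\rangle-\zeta'\nu_n\langle\nu',Y\rangle,\qquad|h\cdot Y|\le(|h|^2+|\nu'|^2)|Y|.$$
Since $|x_n|\ge1$ on $\operatorname{spt}\zeta'$, (F2) shows that Lemma 3.5 applies, with $CH$ in place of $H$. We use it with a fixed $\varphi\ge0$ which is positive on $\overline{D_1}$.

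The density of $\mu$ is bounded below. So by Proposition 3.4, $\mu\llcorner(B_8\setminus G_{ij})$ is carried by a set whose projection has measure at most $C\varepsilon_1$. Off this projection, $\vartheta^{ac}$ comes only from $G_{ij}$, which lies in a graph of small slope. There $\vartheta^{ac}\le\sigma_{ij}(1+C|\nu'|^2)$. By the tilt estimate, $\vartheta^{ac}\le\sigma_{ij}+CH$ on at least half of $D_1$. Lemma 3.5 now gives
$$\vartheta(\varphi)\le\sigma_{ij}+CH.$$

Consider $\eta'=\mu-\partial_nu_n$. For every pair $\{a,b\}\ne\{i,j\}$ we have $|\langle p_a-p_b,e_n\rangle|<\sigma_{ab}$. Hence $\eta\le C\eta'$.

The perimeter in $D_2\times(1,2)$ is at most $CH$. By the relative isoperimetric inequality, $E_i$ fills this cylinder up to volume $CH$. Likewise $E_j$ fills $D_2\times(-2,-1)$ up to volume $CH$. Therefore
$$\eta'(\zeta\varphi)=\vartheta(\varphi)+\int\zeta'\varphi\,u_n\,dx\le\vartheta(\varphi)-\sigma_{ij}+CH\le CH.\qquad∎$$

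## 4 The linearized flow and some estimates

Fix a cone $\mathcal K^J$ with $|J|\ge2$. A *function on $\Sigma$* is a family $w=(w_{ij})$, with $w_{ij}=-w_{ji}$ defined on $\Sigma_{ij}$. We write $\int_\Sigma=\sum_{i<j}\sigma_{ij}\int_{\Sigma_{ij}}$. A vector field $Y$ defines the function $[Y]=(\langle Y,\xi_{ij}\rangle)$.

Let $\rho=e^{-|x|^2/4}$, and let $\mathscr H$ be the closure of $\{[Y]:Y\in C_c^\infty\}$ in $H^1(\Sigma,\rho)$. By cutting off and mollifying, $\mathscr H$ contains $[Y]$ for every Lipschitz $Y$. We call $w$ *compatible* in a ball if $\chi w\in\mathscr H$ for every smooth $\chi$ compactly supported there.

The traces of a compatible function satisfy $\sigma_{ij}w_{ij}+\sigma_{jl}w_{jl}+\sigma_{li}w_{li}=0$ on $\Sigma_{ijl}$. Fix $i_0\in J$, and choose $z$ in the span of the $\xi_{ij}$ so that $w-[z]$ has mean zero on each $\Sigma_{i_0j}\cap B_r$. The Poincaré and trace inequalities on the convex sets $\Sigma_{ij}\cap B_r$ then give
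$$\int_{\Sigma\cap B_r}|w-[z]|^2\le Cr^2\int_{\Sigma\cap B_r}|\nabla w|^2. \tag{4.1}$$
The same holds in any ball in which $\Sigma$ is a cone about the center.

Let $\mathcal L$ be the self-adjoint operator in $L^2(\Sigma,\rho)$ associated with the form $\int_\Sigma|\nabla w|^2\rho$ on $\mathscr H$.

**Lemma 4.2.** *There is $\lambda_1\in(\frac12,1)$ such that the spectrum of $\mathcal L$ lies in $\{0,\frac12\}\cup[\lambda_1,\infty)$. The kernel consists of the functions $[z]$ with $z$ constant. The eigenspace for $\frac12$ consists of the functions $[Ax]$ with $A$ antisymmetric.*

*Proof.* Let $k'=|J|-1$. Write $\Sigma=\Sigma'\times\mathbb R^{n-k'}$, with $\Sigma'$ in the span of the $\xi_{ij}$. Then $\mathcal L$ is the sum of the corresponding operator $\mathcal L'$ on $\Sigma'$ and the Ornstein–Uhlenbeck operator on $\mathbb R^{n-k'}$. The latter has spectrum $\{0,\frac12,1,\dots\}$, with constant and linear functions as its first two eigenspaces. So it suffices to treat $\mathcal L'$.

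Clearly $\mathcal L'[z]=0$. Also $\mathcal L'[Ax]=\frac12[Ax]$, as we see by integrating by parts against $[Y]$. The boundary term on $\Sigma_{ijl}$ is the cyclic sum of $\langle An_{ij},\xi_{ij}\rangle\langle Y,p_i-p_j\rangle\rho$, where $n_{ij}$ is the outer conormal. The three pairs $(n_{ij},\xi_{ij})$ are equally oriented orthonormal bases of one plane. So the first factors agree, and the sum vanishes.

These eigenfunctions span a space of dimension $k'+\binom{k'}2=\binom{k'+1}2$. This is exactly the number of sheets.

Each sheet of $\Sigma'$ is a point or a convex cone containing no line. On a convex set with weight $\rho$, the Neumann spectrum is discrete and the first positive eigenvalue is at least $\frac12$. Equality forces the set to split off a line [GKKO, Theorem 1.1]. So for some $\lambda_1>\frac12$, the Rayleigh quotient is at least $\lambda_1$ for functions with weighted mean zero on every sheet. The codimension of this subspace is at most the number of sheets. By the min–max principle, $\mathcal L'$ has no further spectrum below $\lambda_1$. ∎

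Let $\alpha_0>0$ be the least value of $2\lambda_1-1$ over the finitely many cones.

**Proposition 4.3.** *Let $w(t)$ be compatible in $B_3$, with $w,\nabla w,\partial_tw\in L^2((\Sigma\cap B_3)\times(-9,9))$. Suppose that*
$$\iint_\Sigma\big(\beta_{ij}^{-1}\partial_tw\,[Y]+\nabla w\cdot\nabla[Y]\big)\,dt=0\qquad\text{for all }Y\in C_c^\infty(Q_3;\mathbb R^n). \tag{4.4}$$
*Then there are an antisymmetric matrix $A$ and a constant $C_w$ such that, for all $r<1$,*
$$\int_{-r^2}^{r^2}\int_{\Sigma\cap B_r}|\nabla(w-[Ax])|^2\le C_wr^{m+2+2\alpha_0}.$$

*Proof.* Here constants may depend on $w$. Mollifications of $w$ in time also solve (4.4). Test with $\chi^2w$ and $\chi^2\partial_tw$, and repeat for the time derivatives. This shows that $w$ is smooth in $t\in[-1,1]$ with values in $H^1(\Sigma\cap B_2)$. Each $v=\partial_t^lw(t)$ is compatible and solves $\Delta v=f$ weakly, where $f=\beta_{ij}^{-1}\partial_t^{l+1}w(t)$.

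Say that $f$ has *order* $\gamma\in[-m/2,0]$ if $\int_{\Sigma\cap B_r}f^2\le Cr^{m+2\gamma}$ for $r\le2$. Assume this. Take a radial cutoff $\chi$ between $B_1$ and $B_2$. Since $\nabla\chi$ is tangent to all faces, $\Delta(\chi v)=\hat f$ weakly, where $\hat f=\chi f+2\nabla\chi\cdot\nabla v+v\Delta\chi$ also has order $\gamma$. Put $\tau=e^{-s}$ and $\tilde v(y,s)=(\chi v)(\sqrt\tau\,y)$. Then, for $s\ge0$,
$$\partial_s\tilde v+\mathcal L\tilde v=-\tau\hat f(\sqrt\tau\,\cdot),\qquad\|\tau\hat f(\sqrt\tau\,\cdot)\|_{L^2(\rho)}\le C\tau^{1+\gamma/2}. \tag{4.5}$$
Since $\mathcal L\ge0$, Duhamel's formula shows that $v$ has order $\min(\gamma+1,0)$. All time derivatives of $w$ have order $-m/2$. After finitely many steps they all have order 0, uniformly in $t$.

Now use (4.5) with $\gamma=0$. By Lemma 4.2 and Duhamel's formula,
$$\tilde v=[z]+\sqrt\tau\,[Ay]+O(\tau^{\lambda_1})\quad\text{in }L^2(\rho),\qquad|z|+|A|\le C.$$
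The energy inequality gives the same bound for the gradient of the remainder, in the mean over $[s,s+1]$. Scaling back,
$$\int_{\Sigma\cap B_r}|\nabla(v-[Ax])|^2\le Cr^{m+2\alpha_0}.$$
Taking $v=w(0)$ defines $A$. Taking $v=\partial_tw(t)$ gives $\int_{\Sigma\cap B_r}|\nabla(w(t)-w(0))|^2\le Ct^2r^m$. The proposition follows. ∎

## 5 Decay of the excess

Fix $0<\alpha<\min(\alpha_0,\frac12)$.

**Proposition 5.1.** *There are geometric constants $\varepsilon_2,\theta_1,C_1>0$ with the following property. If $\mathbf E=\mathbf E(X,r,R)\le\varepsilon_2$, then there are $\theta\in[\theta_1,\frac12]$ and a rotation $R'$ such that*
$$|R'-R|\le C_1\mathbf E^{1/2},\qquad\mathbf E(X,\theta r,R')\le\theta^{2\alpha}\mathbf E.$$

Suppose not. After rescaling and rotating, we get a sequence of flows with $0<e:=\mathbf E(0,1,\mathrm{Id})\to0$, for which the conclusion fails with $\theta_1\to0$ and $C_1\to\infty$. We omit the index of the sequence and pass to subsequences freely.

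By Lemmas 2.8 and 2.9, the slices converge in $B_{1/2}$ to one model, uniformly for $|t|<\frac14$. This model coincides with a cone $\mathcal K=\mathcal K^J$ in some ball $B_{11r_0}$. After dilating by $1/r_0$, we have, uniformly in $t$,
$$\Lambda+\eta_t(B_{11})+\int_{Q_{11}}(|V|^2+|h|^2)\,d\mu\le C'e,\qquad|\mathcal E(t)-\mathcal K|_{B_{11}}\to0. \tag{5.2}$$
Constants $C'$, and those implicit in $O(\cdot)$, may depend on the sequence but not on its index.

Proposition 3.4 gives $W,\Phi,G,\hat w$ at each time, with $W\to0$ uniformly. We use these objects only for estimates at fixed times, so their measurability in $t$ plays no role.

### 5.1 The blow-up limit

**Lemma 5.3.** *Let $|J|\ge2$. After translating the flows by vectors tending to zero, $e^{-1/2}\hat w(t)$ is bounded in $H^1(\Sigma\cap B_6)$ and converges in $L^2$, both uniformly in $t$. The limit $w$ satisfies the hypotheses of Proposition 4.3.*

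*Proof.* By (4.1) and Proposition 3.4(c), $\hat w(t)-[z(t)]=O(\sqrt e)$ in $H^1$, with $z(t)\to0$. Translate so that $z(t_0)=0$ at one time $t_0$.

Over a compact subset of the open sheet $\Sigma_{ij}$, the set $\Phi(\Sigma_{ij})$ is the graph of a function $f$ with $\|\nabla f\|_{L^2}=O(\sqrt e)$. If $W^\top$ is the tangential part of $W$, then $\hat w_{ij}(y)=f(y+W^\top(y))$. The maps $\mathrm{id}+sW^\top$, $0\le s\le1$, are uniformly bi-Lipschitz. Hence, locally,
$$\|\hat w_{ij}-f\|_{L^2}\le C\|W\|_\infty\|\nabla f\|_{L^2}=o(\sqrt e).$$

Let $\zeta$ be a test function on the open sheet. Extend it constantly in the normal direction near the sheet, and cut it off before it meets another cell. By Proposition 3.4(a) and (F3),
$$M_\zeta(t):=\int\zeta(\mathbf 1_{K_i}-\mathbf 1_{E_i(t)})=\int_{\Sigma_{ij}}\zeta\hat w_{ij}(t)+o(\sqrt e),\qquad M_\zeta'(t)=\sum_{a\ne i}\int_{\Gamma_{ia}}\zeta\langle V,\nu_{ia}\rangle. \tag{5.4}$$
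By (5.2), $|M_\zeta(t)-M_\zeta(s)|\le C'\sqrt e\,|t-s|^{1/2}$. So $z(t)=O(\sqrt e)$ uniformly. The theorems of Rellich and Arzelà–Ascoli give the asserted convergence. Each $w(t)$ is compatible, being a weak limit of the functions $[W/\sqrt e]$.

By (5.2) and Proposition 3.4(b), the measures $e^{-1/2}\langle V,\nu_{ij}\rangle\mathcal H^m\llcorner\Gamma_{ij}\,dt$ converge to a measure on $\Sigma_{ij}\times(-36,36)$ with an $L^2$ density. By (5.4), this density is $\partial_tw_{ij}$. The complement of $G$ has mass $O(e)$ in $B_7$, and $\Lambda=O(e)$. So (F3) gives, for $Y\in C_c^\infty(Q_3;\mathbb R^n)$,
$$e^{-1/2}\int h\cdot Y\,d\mu\longrightarrow\iint_\Sigma\beta_{ij}^{-1}\partial_tw\,[Y]\,dt.$$

On the other hand, every $u\in BV$ satisfies $\sum_{l,l'}\int(\partial_lY_l\,\partial_{l'}u_{l'}-\partial_lY_{l'}\,\partial_{l'}u_l)=0$. Subtract this identity from the first variation and use (2.6). We obtain
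$$\int\operatorname{div}_SY\,d\mu_t=-\sum_{i<j\le k}\sigma_{ij}\int_{\Gamma_{ij}}\langle\xi_{ij},DY(\nu_{ij}-\xi_{ij})\rangle+O(e).$$
On the graph of $f$, the measure $(\nu_{ij}-\xi_{ij})\mathcal H^m$ equals $(-\nabla f+O(|\nabla f|^2))\,dy$. By Cauchy–Schwarz, an $s$-neighborhood of the boundaries of the sheets contributes $O(\sqrt{se})+o(\sqrt e)$. Hence
$$e^{-1/2}\int\operatorname{div}_SY\,d\mu_t\longrightarrow\int_\Sigma\nabla w(t)\cdot\nabla[Y],$$
boundedly in $t$. Now (F2) gives (4.4). ∎

### 5.2 The excess does not concentrate

Take $A$ from Proposition 4.3, or $A=0$ if $|J|=1$, and let $R=\exp(\sqrt e\,A)$. Fix $\theta\in(0,1)$ and $T=(-\theta^2,\theta^2)$. Let $\bar\eta$, $\bar\eta^A$ and $\varkappa$ be weak limits on $B_6$ of
$$e^{-1}\int_T\eta_t\,dt,\qquad e^{-1}\int_T\eta^R_t\,dt,\qquad e^{-1}\int_T|h|^2\mu_t\,dt.$$
Put $\varpi^A=\big(\int_T|\nabla(w-[Ax])|^2dt\big)\mathcal H^m\llcorner\Sigma$, and let $\varpi^0$ be the same measure with $A=0$.

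**Lemma 5.5.** *We have $\bar\eta^A\le C\varpi^A$ in $B_2$, with $C$ geometric.*

*Proof.* **Step 1: the cells.** We use Allard's isoperimetric inequality [A1, Theorem 7.1]. Since the density of $\mu_t$ is bounded below, it states that for $0\le\varphi\in C_c^1$,
$$\mu_t(\{\varphi\ge1\})\le C\mu_t(\varphi)^{1/m}\int(|\nabla\varphi|+\varphi|h|)\,d\mu_t.$$
If $\varphi$ is supported in $B_6\setminus\Sigma$, then eventually $\mu_t(\operatorname{spt}\varphi)=O(e)$, by Proposition 3.4(b). Using $|h|\le1+|h|^2$ and (5.2), we get
$$\mu(U\times T)=o(e)\qquad\text{for every compact }U\subset B_6\setminus\Sigma. \tag{5.6}$$
Since $\eta^R\le2\mu$, the measure $\bar\eta^A$ is carried by $\Sigma$.

**Step 2: faces of dimension $d\le m-1$.** Let $x_0$ lie in the relative interior of such a face. Take $r$ so small that $\Sigma$ is a cone about $x_0$ in $B_{3r}(x_0)$. Let $z(t)$ be the vector given by (4.1) for $w(t)$ in $B_{2r}(x_0)$, and put $x_1=x_0+\sqrt e\,z(t)$. With $s=|x-x_1|$, set
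$$\varphi=(1-s^2/r^2)_+^3,\qquad\psi_{x_1,r}=m\varphi+s\varphi'.$$
Testing (F2) with $\varphi\cdot(x-x_1)$ and completing the square gives
$$\mu_t(\psi_{x_1,r})=\int\Big(\frac{\varphi'}s|(x-x_1)^\perp|^2-\varphi\,h\cdot(x-x_1)^\perp\Big)d\mu_t\le r^2\int_{B_r(x_1)}|h|^2d\mu_t.$$

Let $u'$ be the function $u$ of the model $\mathcal K+\sqrt e\,z(t)$. In $B_r(x_1)$, the measure $\operatorname{div}u'$ is $m$-homogeneous about $x_1$, so it annihilates $\psi_{x_1,r}$. Hence
$$\eta_t(\psi_{x_1,r})\le r^2\int_{B_r(x_1)}|h|^2d\mu_t+Cr^{-2}\int_{B_r(x_1)}\mathfrak b\,dx,\qquad\mathfrak b=|\langle x-x_1,u-u'\rangle|. \tag{5.7}$$

To estimate $\mathfrak b$, we may replace $\mathcal E(t)$ by $\Phi(\mathcal K)$, at a cost $O(e^{n/m})=o(e)$. Suppose that $x=\Phi(y)$ with $y\in K_i$, and that $x-\sqrt e\,z(t)\in K_j$ with $j\ne i$. Put $\ell=\langle p_i-p_j,y\rangle\ge0$ and $y'=y+\ell q_j\in\Sigma_{ij}$. By the choice of $\lambda_0$,
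$$0\le\mathfrak b(x)=\langle p_j-p_i,W(y)-\sqrt e\,z(t)\rangle-\ell\le\sigma_{ij}\big|\hat w_{ij}(y')-\sqrt e\,\langle z(t),\xi_{ij}\rangle\big|-\ell/2.$$
In particular $\ell=o(1)$. Integrating first in $\ell$ and then in $y'$ gives
$$e^{-1}\int_{B_r(x_1)}\mathfrak b\,dx\le C\int_{\Sigma\cap B_{2r}(x_0)}|w(t)-[z(t)]|^2+o(1).$$
Integrate (5.7) over $T$, pass to the limit, and use (4.1). We obtain
$$\bar\eta(\psi_{x_0,r})\le C\varpi^0(B_{2r}(x_0))+r^2\varkappa(B_{2r}(x_0)). \tag{5.8}$$

Let $\chi\ge0$ be continuous, with compact support in the part of the open face inside $B_3$. Multiply (5.8) by $r^{-d}\chi(x_0)$, integrate over the face, and let $r\to0$. The right side tends to zero, because $\varpi^0$ does not charge the face.

On the left, the functions $r^{-d}\int\chi(x_0)\psi_{x_0,r}\,d\mathcal H^d(x_0)$ are uniformly bounded. They tend to 0 off the face and to $c_d\chi$ on it, where
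$$c_d=(m-d)\int_{\mathbb R^d}(1-|y|^2)_+^3\,dy>0.$$
So $\bar\eta$ does not charge the face in $B_3$. By (2.7), neither does $\bar\eta^A$.

**Step 3: the open sheets.** Let $x_0$ lie in the open sheet $\Sigma_{ij}$, and let $r$ be small. Let $c(t)$ be the mean of $w_{ij}(t)-\langle Ax,\xi_{ij}\rangle$ over $\Sigma_{ij}\cap B_{5r}(x_0)$. Put
$$\mathfrak h(x)=\langle x,R\xi_{ij}\rangle-\sqrt e\,c(t).$$
Apply Proposition 3.6, with the rotated calibration $(Rp_a)$, at scale $r$ about the point of $\{\mathfrak h=0\}$ nearest to $x_0$. Eventually, for all $t\in T$,
$$\eta_t^R(B_{r/2}(x_0))\le C\int_{B_{9r/2}(x_0)}(r^{-2}\mathfrak h^2+r^2|h|^2)\,d\mu_t.$$

At a point $\Phi(y)\in G_{ij}$ we have $\mathfrak h=\hat w_{ij}(y)-\sqrt e\,(\langle Ay,\xi_{ij}\rangle+c(t))+o(\sqrt e)$. Outside $G$, the part within distance $s$ of $\Sigma$ contributes $O(s^2e)+o(e)$ to $\int\mathfrak h^2d\mu$. The rest contributes $o(e)$, by (5.6). Letting $s\to0$ after passing to the limit, and using the Poincaré inequality, we get
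$$\bar\eta^A(B_{r/2}(x_0))\le C\varpi^A(B_{5r}(x_0))+Cr^2\varkappa(B_{5r}(x_0)).$$
Cover a compact subset of the open sheet by such balls, with bounded overlap of the enlarged balls. Letting $r\to0$ proves the lemma. ∎

**Proof of Proposition 5.1.** Lemma 5.5 and Proposition 4.3 give
$$\limsup e^{-1}\eta^R(Q_\theta)\le\bar\eta^A(\overline{B_\theta})\le C'\theta^{m+2+2\alpha_0},$$
with $C'$ independent of $\theta$. The vanishing translations of Lemma 5.3 do not affect this bound. For the original flows it gives
$$\limsup e^{-1}\mathbf E(0,\theta r_0,R)\le C'\theta^{2\alpha_0}+\theta r_0.$$
For a small fixed $\theta$, this is less than $(\theta r_0)^{2\alpha}$. Since $|R-\mathrm{Id}|\le C'\sqrt e$, this contradicts the choice of the sequence. ∎

## 6 Construction of $F$

Assume (1.2). In Sections 6.1 and 6.2, $o(1)$ denotes quantities that tend to zero with $\varepsilon$, uniformly over flows, points and scales.

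### 6.1 Closeness at every point and scale

Let $\varphi$ be a cutoff between $Q_3$ and $Q_4$. By (1.2),
$$\eta(Q_3)\le\mu(\varphi)+\iint\nabla\varphi\cdot u\le\mu^0(Q_4)-\mu^0(\varphi)+C_\varphi\varepsilon.$$
Choosing $\varphi$ close to $\mathbf 1_{Q_4}$ shows that $\eta(Q_3)=o(1)$. By Lemma 2.8, $|\mathcal E(t)-\mathcal K^I|_{B_{5/2}}=o(1)$ for all $|t|<4$.

At each $X\in Q_2$ we iterate Proposition 5.1, starting from $r=1$ and $R=\mathrm{Id}$. The rotations converge to some $R_X$ with $|R_X-\mathrm{Id}|=o(1)$. By (2.7), $\mathbf E(X,r,R_X)\le o(1)r^{2\alpha}$ for $r\le\frac12$. Lemma 2.8 then gives
$$\sup_{|s-t|<r^2}\eta_s^{R_X}(B_r(x))+\int_{Q_r(X)}|V|^2d\mu\le o(1)r^{m+2\alpha}\qquad(r\le\tfrac14). \tag{6.1}$$
Differentiating the measures in (2.6), we find in $Q_2$ that $\mu^f=0$, and that $\nu_{ij}(X)=R_X\xi_{ij}$ almost everywhere on each slice of $\Gamma_{ij}$. In particular $\mu'=0$, and only the phases in $I$ occur. This finishes the proof when $k=0$.

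By (2.7), also $\mathbf E(X,r,\mathrm{Id})=o(1)$. So by Lemmas 2.8 and 2.9, in each $Q_r(X)$ a single model approximates all slices within volume $o(1)r^n$.

Let $Z_i$ be the set of $(x,t)\in Q_2$ such that $E_i(t)$ has density 1 at $x$. By (3.2), Lemma 3.3 applies in $(\mathbb R^n\times\mathbb R,d)$ with $s,\lambda=o(1)$. We obtain a bi-Lipschitz homeomorphism $\Psi(X)=(x-P(X),t)$ with $\|P\|_\infty+\operatorname{Lip}P=o(1)$. In $Q_2$, phase $i$ agrees with $\Psi^{-1}(K_i\times\mathbb R)$ up to null sets. Put $S_L=\Psi^{-1}(\Sigma_L\times\mathbb R)$.

**Lemma 6.2.** *For $X,Y\in S_{ij}\cap Q_{3/2}$ and $d=d(X,Y)$,*
$$|R_X\xi_{ij}-R_Y\xi_{ij}|\le o(1)d^\alpha,\qquad|\langle R_X\xi_{ij},y-x\rangle|\le o(1)d^{1+\alpha}.$$

*Proof.* For $d\ge c$, both bounds follow from the smallness of $R_X-\mathrm{Id}$ and $P$. So let $d$ be small.

The set $S_{ij}\cap Q_d(X)$ has $\mathcal H^mdt$-measure at least $cd^{m+2}$, and it lies in $Q_{2d}(Y)$. Comparing (6.1) at $X$ and at $Y$ gives the first bound, even in $Q_{7/4}$. It follows that each slice of the open sheet is a $C^1$ graph with normal $R_{(\cdot)}\xi_{ij}$.

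Let $\mathbf n=R_X\xi_{ij}$ and $|s-t|\le d^2$. Two points of $S_{ij}$ at time $s$, within $Cd$ of $x$, are joined in $S_{ij}$ by the $\Psi$-preimage of a segment. Integrating along these curves shows that, on this part of the slice, $\langle\mathbf n,\cdot-x\rangle$ is within $o(1)d^{1+\alpha}$ of a constant $c(s)$. We may take $c(t)=0$.

Move $\Psi(X)$ by a large geometric multiple of $d(q_i+q_j)$ and pull back by $\Psi$. This gives a ball $B'$ of radius $d$, centered on the sheet within $Cd$ of $x$, in which only phases $i$ and $j$ occur at these times. By (F3) and (6.1), the volume of $E_i\cap B'$ changes by at most
$$C\int_{Q_{Cd}(X)}|V|\,d\mu\le o(1)d^{m+1+\alpha}.$$
Hence $|c(s)|\le o(1)d^{1+\alpha}$, which gives the second bound. It extends to the discarded times by continuity. ∎

### 6.2 Induction on the spines

Let $\chi$ be a smooth cutoff between $Q_{5/4}$ and $Q_{3/2}$. On $S_{ij}$, let $\omega_{ij}$ be the product, in the sense of jets, of $\chi$ with
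$$\big(-\langle p_i-p_j,x\rangle,\ (R_X-\mathrm{Id})(p_i-p_j)\big).$$
By Lemma 6.2, $\omega_{ij}$ has norm $o(1)$. Moreover, $\omega_{ij}+\omega_{jl}=\omega_{il}$ on $S_{ijl}$, where $\omega_{ii}=0$.

We construct functions $c_0,\dots,c_k$ of $C^{1,\alpha}$ norm $o(1)$ such that
$$\text{the jet of }c_i-c_j\text{ equals }\omega_{ij}\text{ on }S_L\quad\text{whenever }i,j\in L\text{ and }|L|\ge l. \tag{6.3}$$
We argue by descending induction on $l$, that is, from the lowest spine upward. For $l=k+2$, take $c_i=0$.

Assume (6.3) for $l+1$. For each $L$ with $|L|=l$, fix $i_L\in L$. On $S_L$ define the jet
$$\delta_j=c_{i_L}-c_j-\omega_{i_Lj}\quad(j\in L),\qquad\delta_j=0\quad(j\notin L).$$
By the induction hypothesis, $\delta_j$ vanishes on $S_L\cap S_{L'}=S_{L\cup L'}$ for every other $L'$ of size $l$. So it is well defined on the spine $\bigcup_{|L|=l}S_L$.

For $X\in S_L$ and $Y\in S_{L'}$, Lemma 2.5 gives a point of $S_{L\cup L'}$ within $Cd(X,Y)$ of both. Comparing with this point shows that $\delta_j$ has norm $o(1)$ on the whole spine. Extend $\delta_j$ by Whitney's theorem and replace $c_j$ by $c_j+\delta_j$. Then (6.3) holds for $l$.

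**Proof of Theorem 1.1.** With (6.3) established for $l=2$, put $F=x+\sum_jc_jq_j$. Then $\|F-x\|_{C^{1,\alpha}}=o(1)$. On $S_{ij}\cap Q_{5/4}$, the function $\langle p_i-p_j,F\rangle$ vanishes and has gradient $R_X(p_i-p_j)$.

Let $X\in Q_1$ and $\Psi(X)=(y,t)$ with $y\in K_i$. For $j\in I\setminus\{i\}$, put $\ell=\langle p_i-p_j,y\rangle$. We claim that
$$\langle p_i-p_j,F(X)\rangle=(1+o(1))\ell.$$
For $\ell\ge c$ this follows from the uniform bounds. For small $\ell$, compare $X$ with $\Psi^{-1}(y+\ell q_j,t)\in S_{ij}\cap Q_{5/4}$, using that $F\circ\Psi^{-1}(\cdot,t)-\mathrm{id}$ has Lipschitz constant $o(1)$.

Thus $F$ and $\Psi$ pull back the cells to the same sets in $Q_1$. This proves (1.3), at the discarded times by continuity. The normals at $X$ are the vectors $R_X\xi_{ij}$, so the angles are those of the cone.

If $\Lambda=0$, each open sheet is a $C^{1,\alpha}$ graph. By (F2) and (F3), it is a strong solution of $V=\beta_{ij}h$. Parabolic Schauder theory shows that it is smooth. ∎

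### 6.3 Proof of Theorem 1.4

The set of regular points is open by definition. Let $\mathcal D'=\mathcal D+(|V|^2+|h|^2)\mu$ and
$$Z=\{X:\limsup_{r\to0}r^{-m}\mathcal D'(Q_r(X))>0\}.$$
By Vitali's lemma, a bounded part of $Z$ where the upper limit exceeds $\delta$ is covered by cylinders of arbitrarily small radii $r_l$ with $\sum r_l^m\le C_\delta$. Then $\sum r_l^{m+2}$ is arbitrarily small. So almost every time slice of $Z$ is $\mathcal H^m$-null.

Fix such a time $t$. Since $\mu'=0$, at $\mathcal H^m$-almost every $x$ the blow-ups of $\mathcal E(t)$ converge to a single phase or to a flat interface, and the blow-ups of $\mu_t$ converge to the corresponding energy measure. By Remark 2.4, this limit is the cone of a calibration of order 0 or 1.

Take such an $x$ with $(x,t)\notin Z$, and rescale parabolically about $(x,t)$. Then $\mathcal D'(Q_5)\to0$ and $\Lambda\to0$. For $\chi\in C_c^\infty(B_5)$ and $|s|<16$, formula (2.2) gives
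$$|\mu_s(\chi^2)-\mu_0(\chi^2)|\le C_\chi\mathcal D'(Q_5)+C_\chi\mathcal D'(Q_5)^{1/2}\sup_{|s'|<16}\mu_{s'}(\chi^2)^{1/2}.$$
Hence $\mu_s(\chi^2)$ converges to its value on the cone, uniformly in $s$. By (F3), the partitions also converge uniformly in $s$. So (1.2) holds at all small scales, and $(x,t)$ is regular by Theorem 1.1. This completes the proof of Theorem 1.4. ∎

## References

[A1] W. K. Allard, On the first variation of a varifold, *Ann. of Math.* 95 (1972).

[A2] W. K. Allard, An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled, *Proc. Sympos. Pure Math.* 44 (1986).

[B] K. Brakke, *The Motion of a Surface by Its Mean Curvature*, Princeton, 1978.

[CES] M. Colombo, N. Edelen, L. Spolaor, The singular set of minimal surfaces near polyhedral cones, arXiv:1709.09957.

[DDT] G. David, T. De Pauw, T. Toro, A generalization of Reifenberg's theorem in $\mathbb R^3$, *Geom. Funct. Anal.* 18 (2008).

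[DGS] G. De Philippis, C. Gasparetto, F. Schulze, A short proof of Allard's and Brakke's regularity theorems, *Int. Math. Res. Not.* (2024).

[FHLS] J. Fischer, S. Hensel, T. Laux, T. Simon, The local structure of the energy landscape in multiphase mean curvature flow, arXiv:2003.05478.

[GKKO] N. Gigli, C. Ketterer, K. Kuwada, S. Ohta, Rigidity for the spectral gap on RCD$(K,\infty)$-spaces, *Amer. J. Math.* 142 (2020).

[HL] S. Hensel, T. Laux, Weak-strong uniqueness for the mean curvature flow of double bubbles, arXiv:2108.01733.

[KT] K. Kasai, Y. Tonegawa, A general regularity theory for weak mean curvature flow, *Calc. Var.* 50 (2014).

[Le] G. P. Leonardi, Infiltrations in immiscible fluids systems, *Proc. Roy. Soc. Edinburgh A* 131 (2001).

[LM] G. Lawlor, F. Morgan, Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms, *Pacific J. Math.* 166 (1994).

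[LO1] T. Laux, F. Otto, Convergence of the thresholding scheme for multi-phase mean-curvature flow, *Calc. Var.* 55 (2016).

[LO2] T. Laux, F. Otto, Brakke's inequality for the thresholding scheme, *Calc. Var.* 59 (2020).

[LZ] X. Liang, S. Zhang, A generalization of Reifenberg's theorem in $\mathbb R^N$ for flat cones, arXiv:2604.11418.

[M] F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge, 2012.

[MR] T. Miura, F. Rupp, Calibration energy and mean curvature flow, arXiv:2606.04586.

[Si] L. Simon, Cylindrical tangent cones and the singular set of minimal submanifolds, *J. Differential Geom.* 38 (1993).

[St] E. M. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton, 1970.

[ST1] S. Stuvard, Y. Tonegawa, On the existence of canonical multi-phase Brakke flows, arXiv:2109.14415.

[ST2] S. Stuvard, Y. Tonegawa, The epsilon-regularity theorem for Brakke flows near triple junctions, arXiv:2510.02969.

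[SW] F. Schulze, B. White, A local regularity theorem for mean curvature flow with triple edges, arXiv:1605.06592.

[T] J. E. Taylor, The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces, *Ann. of Math.* 103 (1976).

[TW] Y. Tonegawa, N. Wickramasekera, The blow up method for Brakke flows: networks near triple junctions, arXiv:1504.01212.

[W] B. White, Regularity of the singular sets in immiscible fluid interfaces and solutions to other Plateau-type problems, *Miniconference on Geometry and Partial Differential Equations* (Canberra, 1985), 1986.
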